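\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Alg}{\operatorname{Alg}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\inte}{\operatorname{int}}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Com}{\mathsf{Com}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cA}{\mathcal{A}}
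\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fz}{\mathfrak{z}}

\begin{document}
\title{The integral Cerf lemma for the little cubes operads and\\ embedding calculus in codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $n\geq 3$ the derived space of operad maps $E_{n-1}\to E_n$ is weakly equivalent to the space of orientation preserving automorphisms of $E_n$. This holds on all components and without localization. We also prove an isotopy extension theorem for the embedding calculus that applies along hypersurfaces, and use it to identify the error of the calculus in codimension one.
\end{abstract}

\maketitle

\section{Introduction}

Let $E_n$ be the topological operad of little $n$-cubes, and let $\iota\colon E_{n-1}\to E_n$ be the map that multiplies each cube by an interval. We write $\Map(E_m,E_n)$ for the derived space of operad maps. Every derived endomorphism of $E_n$ is invertible \cite{HKK}, so that $\Map(E_n,E_n)=\Aut(E_n)$. An automorphism acts on $E_n(2)\simeq S^{n-1}$ with degree $\pm1$, and $\Aut^+(E_n)$ denotes the union of the components of degree $+1$. The reflection $\rho$ in the last coordinate has degree $-1$ and satisfies $\rho\iota=\iota$.

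Our main result is the following.

\begin{thm}[Cerf lemma and Schoenflies theorem for operads]\label{thm:main}
Let $n\geq 3$. Every homotopy fiber of the restriction map $\iota^*\colon\Aut(E_n)\to\Map(E_{n-1},E_n)$ is equivalent to a set with two elements, which are exchanged by $\rho$. Hence
\[
\iota^*\colon \Aut^+(E_n)\longrightarrow \Map(E_{n-1},E_n)
\]
is a weak equivalence.
\end{thm}

Surjectivity on $\pi_0$ is the Schoenflies theorem: an arbitrary map $E_{n-1}\to E_n$ is carried to $\iota$ by an automorphism of the target. The statement on loop spaces is the counterpart of Cerf's equivalence $\Diff_\partial(D^n)\simeq\Omega\Emb_\partial(D^{n-1},D^n)$ \cite{Cerf}.

This rigidity was first seen by V.~Turchin and T.~Willwacher \cite{TW}. They showed that $\iota$ is not formal over $\R$, and that the real homology of its deformation complex is generated by derivations of $E_n$. They called the second result the algebraic Cerf lemma and conjectured a sharper version for Hopf operads. The rational theory was completed by Fresse, Turchin and Willwacher \cite{FTW}, who described $\Map(E_m,E_n^\Q)$ by graph complexes. For $n=2$ there is a related theorem of Furusho \cite{Furusho}: in characteristic zero a solution of the pentagon equation satisfies the hexagon equations, once a certain square root has been chosen.

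These results give no information on torsion, and they do not say which rational maps come from integral ones. In fact the Schoenflies theorem is false rationally, since there is a map $E_{n-1}\to E_n^\Q$ that factors through the commutative operad. Theorem~\ref{thm:main} shows that nothing of this kind happens over $\Z$. Together with \cite[Theorem~1]{TW} it implies that \emph{every} map of topological operads $E_{n-1}\to E_n$, $n\geq3$, is non-formal over $\R$.

Our proof uses neither formality nor graphs. We think of a map $f\colon E_{n-1}\to E_n$ as a hyperplane in $\R^n$ and define its complement as a homotopy limit of complements of finite sets. A form of Alexander duality shows that the cochains attached to this limit form a ring of rank two in degree zero. This ring is binomial, so it is $\Z\times\Z$, and $f$ has exactly two sides. We then show that the configurations on either side form a copy of $E_n$, and that choosing a side is the same as extending $f$ to $E_n$. The case $n=2$ is not covered, because a punctured plane is in general not a nilpotent space.

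The same way of computing limits applies to manifolds. It is suggested in \cite{TW} that the Goodwillie--Weiss calculus should remain useful in codimensions zero and one. The basic geometric tool for passing between these codimensions is isotopy extension, and we prove it for the limit $T_\infty$ of the Goodwillie--Weiss tower.

\begin{thm}[Isotopy extension]\label{thm:ie}
Let $N$ be a simply connected smooth manifold without boundary, of dimension $n\geq3$ and with finitely generated homology. Let $M$ be a compact $n$-manifold, $K\subset\inte M$ a compact submanifold of codimension zero, and $e\colon K\to N$ an embedding such that every component of $N\setminus e(K)$ is simply connected. Then there is a homotopy fiber sequence over $e$,
\[
T_\infty\Emb_\partial\bigl(M\setminus\inte K,\,N\setminus e(\inte K)\bigr)\longrightarrow T_\infty\Emb(M,N)\longrightarrow T_\infty\Emb(K,N),
\]
compatible with the usual fiber sequence of embedding spaces.
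\end{thm}

Here the subscript $\partial$ means that embeddings agree with $e$ on $\partial K$. Knudsen and Kupers \cite[Theorem~6.1]{KnK} proved such a theorem for $K$ of handle dimension at most $n-3$, using the convergence of the tower for $K$. Theorem~\ref{thm:ie} has no condition on the handle dimension, and the complement may be disconnected. Its proof extends a formula of Tillmann and Weiss \cite{TiW} for complements, known in codimension at least three, to all codimensions. Some condition on fundamental groups is necessary, see Remark~\ref{rem:sharp}.

Taking for $K$ a thickened hypersurface, we can measure how far the calculus is from converging in codimension one. For $M\subset N$, let $\Phi(M,N)$ be the homotopy fiber of $\Emb(M,N)\to T_\infty\Emb(M,N)$ over the inclusion. Define $\Phi_\partial$ in the same way for embeddings with a boundary condition.

\begin{thm}\label{thm:defect}
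Let $N$ be a closed simply connected spin manifold of dimension $n\geq5$. Let $P\subset N$ be a closed connected hypersurface whose two sides are simply connected, for example a simply connected hypersurface. Then
\[
\Omega\,\Phi(P,N)\simeq\Phi_\partial(D^n,D^n).
\]
\end{thm}

The right-hand side depends only on $n$. It is the loop space of the $\mathcal{D}\mathrm{isc}$-structure space of $D^n$, introduced and studied by Krannich and Kupers \cite{KK1}.

\section{Notation and prerequisites}\label{sec:notation}

We use the language of $\infty$-categories \cite{HTT,HA}. All limits, colimits, fibers and mapping spaces are understood in the homotopy sense. Operads are $\infty$-operads, and $E_n(0)$ is a point. Discarding arity zero does not change $\Map(E_m,E_n)$ \cite{HKK}. Throughout the paper $n\geq3$ and $m=n-1$.

\subsection{Right modules}
Let $\cC$ be the monoidal envelope of $E_n$. Its objects are the finite sets, its tensor product is the disjoint union, and
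\[
\Map_\cC(J,J')=\coprod_{\alpha\colon J\to J'}\ \prod_{j\in J'}E_n(\alpha^{-1}(j)).
\]
The unit $\emptyset$ is an initial object. If $\pt$ denotes a one-element set, then $\Map_\cC(\pt,J)\simeq J$.

Let $\cP$ be the $\infty$-category of presheaves of spaces on $\cC$, that is, of right $E_n$-modules, with the Day convolution. We identify $\cC$ with the representable presheaves and write $A$ for the presheaf represented by $\pt$. Thus $A(J)=E_n(J)$. For $G,G'\in\cP$ we have
\begin{equation}\label{equ:day}
(G\otimes G')(\emptyset)=G(\emptyset)\times G'(\emptyset),\qquad
(G\otimes G')(\pt)=G(\pt)\times G'(\emptyset)\ \sqcup\ G(\emptyset)\times G'(\pt).
\end{equation}
Indeed, these formulas hold for representables, and both sides preserve colimits in each variable.

The operad $E_n$ is the endomorphism operad of $A$, and $A$ has a contractible space of self-maps. Hence $\Map(\cO,E_n)$ is the space of $\cO$-algebra structures on $A$, for $\cO=E_m$ or $E_n$. We abbreviate $\Alg=\Alg_{E_m}(\cP)$. This $\infty$-category is symmetric monoidal, and its unit is initial.

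\subsection{Centralizers}\label{ss:centralizers}
Let $\varphi\colon B\to B'$ be a map in $\Alg$, and let $\cM$ be the $\infty$-category of $E_m$-modules over $B$ in $\cP$. It is tensored over $\cP$, and contains $B$ and $B'$. We use the following two results.

First, by \cite[Theorem~5.3.1.30]{HA}, the map $\varphi$ has a \emph{centralizer} $\fz\in\Alg$. It is characterized by
\begin{equation}\label{equ:centralizer}
\Map_{\Alg}(C,\fz)\simeq\fib_\varphi\bigl(\Map_{\Alg}(C\otimes B,B')\to\Map_{\Alg}(B,B')\bigr),\qquad C\in\Alg,
\end{equation}
and its underlying presheaf is $\fz(J)=\Map_\cM(J\otimes B,B')$. Restriction along the unit of $B$ defines a map of algebras $\pi\colon\fz\to B'$.

Second, by \cite[Proposition~3.16]{Francis}, $\cM$ is the $\infty$-category of left modules over the factorization homology $U=\int_{\R^m\setminus0}B$. As a presheaf,
\begin{equation}\label{equ:U}
U=\colim_V B^{\otimes\pi_0V},
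\end{equation}
where $V$ runs over the $\infty$-category of finite disjoint unions of discs embedded in $\R^m\setminus0$. This $\infty$-category is sifted \cite[\S5.5.2]{HA}. We write $F(G)=U\otimes G$ for the free module on $G\in\cP$.

Centralizers were used in a related way in \cite{KK2}, to deloop the Goodwillie--Weiss tower.

\section{Review of derived binomial rings}\label{sec:binomial}

A ring is \emph{binomial} if it is commutative, torsion free, and closed under the operations $x\mapsto\binom{x}{r}$. Binomial rings give a model of integral homotopy theory, as was shown by Horel \cite{Horel}, by Kubrak, Shuklin and Zakharov \cite{KSZ}, and by Antieau \cite{Antieau}. We use the $\infty$-category of \emph{derived binomial rings} of \cite{KSZ}. It has all limits and colimits, and its initial object is $\Z$. For a space $Y$ and a derived binomial ring $R$ put
\[
\Z^Y=\lim_Y\Z,\qquad \langle R\rangle=\Map(R,\Z).
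\]
The underlying complex of $\Z^Y$ is the singular cochain complex $C^*(Y)$. Maps $Y\to\langle R\rangle$ are the same as maps $R\to\Z^Y$.

\begin{thm*}[\cite{KSZ}]\leavevmode
\begin{enumerate}
\item[(B1)] The forgetful functor from derived binomial rings to the unbounded derived category of $\Z$ is conservative and preserves sifted colimits. The forgetful functor to $E_\infty$-algebras preserves all colimits.
\item[(B2)] Ordinary binomial rings form the full subcategory of those derived binomial rings whose underlying complex is a torsion free group in degree zero.
\item[(B3)] If $Y$ is a connected nilpotent space of finite type, then $Y\to\langle\Z^Y\rangle$ is an equivalence.
\end{enumerate}
\end{thm*}

We record what we need in one lemma. The idea of computing a limit of spaces through its (co)homology goes back to Bousfield \cite{Bousfield} and Goerss \cite{Goerss}. What matters here is that the limit may be disconnected.

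\begin{lemma}\label{lem:bin}\leavevmode
\begin{enumerate}
\item[(a)] Let $I$ be sifted, and let $t\mapsto Y_t$ be a functor from $I^{\mathrm{op}}$ to simply connected spaces of finite type. Put $R=\colim_t\Z^{Y_t}$. Then $\lim_tY_t\simeq\langle R\rangle$, and the underlying complex of $R$ is $\colim_tC^*(Y_t)$.
\item[(b)] If the cohomology of $R$ is a free abelian group of finite rank $r$ in degree zero, then $\Sigma=\langle R\rangle$ is a set with $r$ elements and $R\simeq\Z^\Sigma$.
\item[(c)] Let $\Sigma$ be a finite set and $\Z^\Sigma\to R$ a map. For $c\in\Sigma$ let $R_c$ be the pushout of $R$ along the evaluation $\Z^\Sigma\to\Z$ at $c$. Then $\langle R_c\rangle$ is the fiber of $\langle R\rangle\to\Sigma$ over $c$, and $H^*(R)\to H^*(R_c)$ is the projection onto the summand defined by the idempotent of $c$.
\item[(d)] The map $Y\to\langle\Z^Y\rangle$ is an equivalence if $Y$ is a finite disjoint union of simply connected spaces of finite type.
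\end{enumerate}
\end{lemma}

\begin{proof}
The functor $\langle-\rangle$ takes colimits to limits, so (a) follows from (B1) and (B3).

In (b), $R$ is an ordinary binomial ring by (B2). For a prime $p$ we have $x^p-x\equiv p!\binom{x}{p}\equiv0$ modulo $pR$. Hence $R/p$ is reduced for every $p$, so $R$ is finite \'etale over $\Z$. By Minkowski's theorem $R\cong\Z^r$ as a ring. By (B2) again, $\langle R\rangle$ is the set of ring homomorphisms $R\to\Z$.

In (c), the first claim is the universal property of the pushout. By (B1) the underlying complex of $R_c$ is $R\otimes_{\Z^\Sigma}\Z$. The second claim follows because $\Z$ is a direct summand of $\Z^\Sigma$.

For (d), apply (c) to $\Z^{\pi_0Y}\to\Z^Y$ and use (B3) on each component.
\end{proof}

\section{The centralizer and its sides}\label{sec:sides}

Fix an arbitrary operad map $f\colon E_m\to E_n$, and use it to regard $A$ as an object of $\Alg$. Fix also $k\geq1$ and an arbitrary map of algebras
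\[
\varphi\colon B=A^{\otimes k}\longrightarrow A.
\]
Let $\fz$, $\pi$, $\cM$, $U$ and $F$ be as in Section~\ref{ss:centralizers}. The goal of this section is the following statement.

\begin{prop}\label{prop:covering}
There is a set $\Sigma$ with $k+1$ elements and an equivalence
\[
\Map_{\Alg}(A,\fz)\simeq\Sigma\times\Map_{\Alg}(A,A)
\]
under which composition with $\pi$ is the second projection.
\end{prop}

One should picture $\varphi$ as $k$ disjoint hyperplanes in $\R^n$. The proposition says that one more hyperplane can be put into any of the $k+1$ complementary regions, and that each region looks like $\R^n$.

\subsection{A sifted resolution}
Let $\cT\subset\cM$ be the full subcategory on the free modules $F(t)$, where $t$ is a finite set. The functors $\Map_\cM(F(t),-)$ are the evaluations of the underlying presheaf. They preserve colimits and are jointly conservative, so $\cM$ is the $\infty$-category of presheaves on $\cT$ \cite[Corollary~5.1.6.11]{HTT}. Put $I=\cT_{/B}$. We denote an object $F(t)\to B$ of $I$ simply by $t$. Then
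\begin{equation}\label{equ:resolution}
B\simeq\colim_{t\in I}F(t)\qquad\text{in }\cM.
\end{equation}

\begin{lemma}\label{lem:sifted}\leavevmode
\begin{enumerate}
\item[(a)] We have $U(\emptyset)\simeq*$. The module map $U=F(\emptyset)\to B$ given by the unit of $B$ induces on values at $\pt$ the projection $S^{m-1}\times\{1,\dots,k\}\to\{1,\dots,k\}$.
\item[(b)] The $\infty$-category $I$ is sifted, and $t=\emptyset$ is an initial object.
\end{enumerate}
\end{lemma}

\begin{proof}
The presheaf $B^{\otimes\pi_0V}$ is representable. Its value at $\emptyset$ is a point and its value at $\pt$ is $\pi_0V\times\{1,\dots,k\}$. The colimit of $V\mapsto\pi_0V$ is $\R^m\setminus0$, so \eqref{equ:U} gives the asserted values of $U$. The description of the map is trivial for $k=1$. It follows in general by naturality with respect to the $k$ inclusions $A\to B$. This proves (a).

By (a) and \eqref{equ:day}, the spaces $\Map_\cM(F(\emptyset),F(t))=(U\otimes t)(\emptyset)$ and $\Map_\cM(F(\emptyset),B)=B(\emptyset)$ are contractible. So $\emptyset$ is initial in $I$.

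For $s,s'\in\cT$ and $G\in\cM$ consider the natural map
\begin{equation}\label{equ:flat}
\colim_{t\in\cT_{/G}}\Map_\cT(s,t)\times\Map_\cT(s',t)\longrightarrow\Map_\cM(s,G)\times\Map_\cM(s',G).
\end{equation}
As a functor of $G$, the source is a left Kan extension along the Yoneda embedding, so it preserves colimits. The target preserves sifted colimits. The map is an equivalence for $G\in\cT$, and therefore for all $G$ in the closure of $\cT$ under sifted colimits.

The module $B$ lies in this closure. Indeed, it is the realization of the bar construction, whose terms are $F(U^{\otimes p}\otimes B)$, and by \eqref{equ:U} each $U^{\otimes p}\otimes B$ is a sifted colimit of representables. Now let $s,s'\in I$, and take the fiber of \eqref{equ:flat}, for $G=B$, over the corresponding point. We find that
\[
\colim_{t\in I}\Map_I(s,t)\times\Map_I(s',t)\simeq*.
\]
The left-hand side is the classifying space of $I_{s/}\times_II_{s'/}$. Hence the diagonal of $I$ is cofinal \cite[Theorem~4.1.3.1]{HTT}, and $I$ is sifted.
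\end{proof}

For a finite set $J$ and $t\in\cT$ put
\[
W_t(J)=\Map_\cM(J\otimes F(t),A)\simeq E_n(J\sqcup t).
\]
This is a contravariant functor of $J\in\cC$ and of $t\in\cT$. The identification with $E_n(J\sqcup t)$ is natural in $J$, and in those morphisms of $\cT$ that come from $\cC$. By \eqref{equ:resolution},
\begin{equation}\label{equ:limit}
\fz(J)\simeq\lim_{t\in I^{\mathrm{op}}}W_t(J),
\end{equation}
and $\pi$ is the projection to $W_\emptyset(J)=A(J)$.

\subsection{Alexander duality}
The unit of $\fz$ is a point $u\in\fz(\emptyset)$. Define a presheaf $X$ by
\[
X(J)=\fib_u\bigl(\fz(J)\to\fz(\emptyset)\bigr).
\]
In the geometric picture, $X(J)$ is the configuration space of the complement of the hyperplanes. We write $\pi$ also for the composite $X\to\fz\to A$.

Let $J_+=J\sqcup\{*\}$ and $x\in X(J)$. By \eqref{equ:limit}, $x$ determines compatible points $x_t\in W_t(J)$. Put
\[
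Y_t=\fib_{x_t}\bigl(W_t(J_+)\to W_t(J)\bigr),\qquad R(J,x)=\colim_{t\in I}\Z^{Y_t}.
\]
The space $Y_t$ is equivalent to $\R^n$ with $|J|+|t|$ points removed. It is a finite wedge of $(n-1)$-spheres, and so it is simply connected. For $J=\emptyset$ there is only one choice of $x$, and we denote the resulting ring by $R'$. Forgetting the inputs in $J$ gives a map $R'\to R(J,x)$.

\begin{lemma}\label{lem:duality}
Let $R=R(J,x)$.
\begin{enumerate}
\item[(a)] The fiber of $X(J_+)\to X(J)$ over $x$ is $\langle R\rangle$.
\item[(b)] The group $H^0(R)$ is free of rank $k+1$, we have $H^{n-1}(R)\cong\Z^J$, and all other cohomology groups of $R$ vanish.
\item[(c)] The map $\Z^{Y_\emptyset}\to R$ is an isomorphism on $H^{n-1}$, and the map $R'\to R$ is an isomorphism on $H^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{equ:limit} the fiber in (a) is $\lim_tY_t$. So (a) follows from Lemmas~\ref{lem:bin}(a) and~\ref{lem:sifted}(b), which also show that the underlying complex of $R$ is $\colim_tC^*(Y_t)$.

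We determine $H^{n-1}(Y_t)$ as a functor of $t$. Fix a generator $\omega$ of $H^{n-1}(E_n(2))$. An element $a\in J$ and a morphism $\beta\colon F(\pt)\to F(t)$ in $\cT$ define maps
\[
Y_t\to W_t(J_+)\to W_\emptyset(\{*,a\})=E_n(2),\qquad
Y_t\to W_t(\{*\})\xrightarrow{\ \beta^*\ }W_\pt(\{*\})=E_n(2),
\]
where in both cases $*$ is the first input. Let $\omega_a$ and $\omega_\beta$ be the pullbacks of $\omega$. A morphism $\gamma\colon t\to t'$ of $I$ sends $\omega_a$ to $\omega_a$ and $\omega_\beta$ to $\omega_{\gamma\beta}$.

By \eqref{equ:day},
\[
\Map_\cT(F(\pt),F(t))=(U\otimes t)(\pt)=U(\pt)\sqcup t.
\]
The morphisms $\beta$ in the first summand factor through $F(\emptyset)$. For them $\omega_\beta=0$, because $W_\emptyset(\{*\})=E_n(1)$ is contractible. The morphisms in the second summand come from the inclusions $\pt\to t$ in $\cC$. Their classes, together with the $\omega_a$, are the linking classes of the punctures, and they form a basis of $H^{n-1}(Y_t)$. Let $K_t\simeq t_+$ be the cofiber of the map
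\[
U(\pt)=\Map_\cT(F(\pt),F(\emptyset))\longrightarrow\Map_\cT(F(\pt),F(t)).
\]
We have obtained an isomorphism, natural in $t\in I$,
\begin{equation}\label{equ:linear}
H^{n-1}(Y_t)\cong\Z^J\oplus\widetilde H_0(K_t).
\end{equation}

The cofiber $\widetilde C^*(Y_t)$ of $\Z\to C^*(Y_t)$ has cohomology only in degree $n-1$, and the reduced chain complex $\widetilde C_*(K_t)$ has homology only in degree $0$. A diagram of complexes with cohomology in a single degree is determined by that cohomology. Hence \eqref{equ:linear} identifies the diagram $\widetilde C^*(Y_t)$ with the $(n-1)$-fold desuspension of $\Z^J\oplus\widetilde C_*(K_t)$.

The $\infty$-category $I$ is weakly contractible. By \eqref{equ:resolution} and Lemma~\ref{lem:sifted}(a) we get
\[
\colim_{t\in I}K_t\simeq\operatorname{cofib}\bigl(U(\pt)\to B(\pt)\bigr)\simeq\bigvee_kS^m.
\]
So the cofiber of $\Z\to R$ is the sum of $\Z^J$ in cohomological degree $n-1$ and $\Z^k$ in cohomological degree $n-1-m=0$. This proves (b).

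In terms of \eqref{equ:linear}, the two maps in (c) are induced by the inclusions of the first and of the second summand. This proves (c).
\end{proof}

\subsection{The sides}
Put $\Sigma=X(\pt)$. By Lemma~\ref{lem:duality}, applied to $J=\emptyset$, we have $\Sigma=\langle R'\rangle$, and $R'$ is free of rank $k+1$ in degree zero. By Lemma~\ref{lem:bin}(b), \emph{$\Sigma$ is a set with $k+1$ elements and $R'\simeq\Z^\Sigma$.} We call its elements the \emph{sides} of $\varphi$.

For $c\in\Sigma$, let $X_c(J)\subset X(J)$ be the union of those components whose restriction along every morphism $\pt\to J$ is $c$. These spaces form a subpresheaf $X_c\subset X$. A map of presheaves $G\to X$ factors through $X_c$ if and only if it sends $G(\pt)$ to $c$.

\begin{lemma}\label{lem:side}
For every $c\in\Sigma$ the map $\pi\colon X_c\to A$ is an equivalence.
\end{lemma}

\begin{proof}
By the Yoneda lemma, $c\in X_c(\pt)$ defines a map $\sigma\colon A\to X_c$. It is a section of $\pi$, since $A(\pt)$ is contractible. We argue by induction on the size of $J$. For $J=\emptyset$ both spaces are contractible. Assume that $\pi\colon X_c(J)\to A(J)$ is an equivalence. Then it is enough to compare the fibers of $X_c(J_+)\to X_c(J)$ and $A(J_+)\to A(J)$ over the points $x=\sigma(o)$ and $o$, for each $o\in A(J)$.

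The second fiber is $Y_\emptyset$. The first is the preimage of $c$ under $\langle R\rangle\to\langle R'\rangle=\Sigma$, where $R=R(J,x)$. By Lemma~\ref{lem:bin}(c) it is $\langle R_c\rangle$. The map between the fibers is obtained by applying $\langle-\rangle$ to the composite
\[
g\colon\Z^{Y_\emptyset}\longrightarrow R\longrightarrow R_c.
\]
We show that $g$ is an equivalence. The map $\sigma$ restricts to a section $Y_\emptyset\to\langle R_c\rangle$. Its adjoint $R_c\to\Z^{Y_\emptyset}$ is a left inverse of $g$, so $g$ is injective on cohomology. By Lemma~\ref{lem:duality}(b), $R_c$ has cohomology only in degrees $0$ and $n-1$. By Lemma~\ref{lem:duality}(c) we have $H^0(R)=\Z^\Sigma$, so $H^0(R_c)=\Z$ and $g$ is onto in degree $0$. In degree $n-1$ the first factor of $g$ is an isomorphism by Lemma~\ref{lem:duality}(c), and the second is a projection onto a summand. Hence $g$ is onto in this degree as well.
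\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:covering}]
Evaluation at $\emptyset$ is a symmetric monoidal functor from $\cP$ to spaces. It is left adjoint to the functor $S\mapsto\underline S$ that forms constant presheaves. This adjunction therefore lifts to $E_m$-algebras, and
\[
X=\fz\times_{\underline{\fz(\emptyset)}}\underline{*}
\]
is a pullback in $\Alg$. As $A(\emptyset)=*$ is the initial $E_m$-algebra in spaces, the space of algebra maps from $A$ to any $\underline S$ is contractible. Thus $\Map_{\Alg}(A,\fz)\simeq\Map_{\Alg}(A,X)$.

Next, $X_c$ is a subalgebra of $X$. To see this, take an operation in $E_m(r)$ and consider the resulting map $X_c^{\otimes r}\to X^{\otimes r}\to X$. By \eqref{equ:day}, the value of the source at $\pt$ consists of $r$ copies of $c$. On the $i$-th copy the map is given by the operation with units inserted in all slots but the $i$-th, which is the identity. So the map factors through $X_c$. Since $X_c\to X$ is a monomorphism, $X_c$ inherits an algebra structure, and an algebra map to $X$ factors through $X_c$ exactly when its underlying map does.

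An algebra map $A\to X$ sends the point $A(\pt)$ to a single side. Hence
\[
\Map_{\Alg}(A,X)\simeq\coprod_{c\in\Sigma}\Map_{\Alg}(A,X_c).
\]
By Lemma~\ref{lem:side}, $\pi$ identifies each summand with $\Map_{\Alg}(A,A)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Fix $f\colon E_m\to E_n$, and regard $A$ as an object of $\cA=\Alg_{E_m}(\cC)$, a full monoidal subcategory of $\Alg$. The additivity theorem \cite[Theorem~5.1.2.2]{HA} gives $\Alg_{E_n}(\cC)\simeq\Alg_{E_1}(\cA)$, and identifies restriction along $\iota$ with the forgetful functor. So the fiber of $\iota^*$ over $f$ is the space of $E_1$-algebra structures on the object $A\in\cA$.

We rewrite this space using the reduced endomorphism operad of $A$, as in \cite[\S2.2]{SY}. Let $\cA^\otimes$ be the operad underlying $\cA$. It is unital, because the unit of $\cA$ is initial. Let $\cA^\sqcup$ be the cocartesian operad on $\cA$. By \cite[Proposition~2.4.3.9]{HA}, a map from a unital operad to $\cA^\sqcup$ is the same as a functor on the underlying $\infty$-categories. Thus the identity functor gives a map $\cA^\otimes\to\cA^\sqcup$, the object $A$ gives a map $\Com\to\cA^\sqcup$, and $\Map(E_1,\cA^\sqcup)$ is the space of objects of $\cA$. Put $\cQ=\cA^\otimes\times_{\cA^\sqcup}\Com$. Then
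\begin{equation}\label{equ:fiber}
\fib_f(\iota^*)\simeq\Map(E_1,\cQ).
\end{equation}
The operad $\cQ$ has one color, and
\[
\cQ(k)=\fib_{(\id,\dots,\id)}\bigl(\Map_\cA(A^{\otimes k},A)\to\Map_\cA(A,A)^k\bigr).
\]
In particular $\cQ(0)$ and $\cQ(1)$ are contractible.

\begin{lemma}\label{lem:count}
The space $\cQ(k)$ is equivalent to a set with $k!$ elements, and the symmetric group $\bbS_2$ acts freely on $\cQ(2)$.
\end{lemma}

\begin{proof}
Let $k\geq1$, and consider the map $\cQ(k+1)\to\cQ(k)$ that inserts the nullary operation in the first slot. Its fiber over a point with underlying algebra map $\varphi$ is the fiber of
\[
\Map_\cA(A\otimes A^{\otimes k},A)\longrightarrow\Map_\cA(A,A)\times\Map_\cA(A^{\otimes k},A)
\]
over $(\id,\varphi)$. By \eqref{equ:centralizer} this is the fiber of $\Map_{\Alg}(A,\fz)\to\Map_{\Alg}(A,A)$ over $\id$, where $\fz$ is the centralizer of $\varphi$. By Proposition~\ref{prop:covering} it is a set with $k+1$ elements. The first claim follows by induction.

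Forgetting the algebra structures gives an $\bbS_2$-equivariant map $\cQ(2)\to E_n(2)$. Since $\cQ(2)$ is discrete, a fixed element would give a homotopy fixed point of the antipodal action on $S^{n-1}$. This would be a homotopy section of $\R P^{n-1}\to\R P^\infty$, which is excluded by mod $2$ cohomology.
\end{proof}

So $\cQ$ is an operad in sets. The operad $E_1$ is the unital associative operad, and the unit axioms are automatic because $\cQ(1)$ is a point. Hence $\Map(E_1,\cQ)$ is the set of $\mu\in\cQ(2)$ that satisfy $\mu\circ_1\mu=\mu\circ_2\mu$.

We claim that both elements of $\cQ(2)$ satisfy this equation. Let $\mu$ be one of them. By Lemma~\ref{lem:count} the other is its opposite. Consider the map
\[
r\colon\cQ(3)\longrightarrow\cQ(2)^3
\]
given by restricting to the three pairs of inputs. We have $r(\mu\circ_1\mu)=(\mu,\mu,\mu)=r(\mu\circ_2\mu)$. The six permutations of $\mu\circ_1\mu$ have six different images under $r$, one for each linear order of the inputs. As $\cQ(3)$ has only six elements, $r$ is injective, and the claim follows.

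By \eqref{equ:fiber}, the fiber of $\iota^*$ over $f$ is therefore a set with two elements. Since $\rho\iota=\iota$, precomposition with $\rho$ acts on this fiber. It changes the sign of the degree. Hence it exchanges the two elements, and exactly one of them lies in $\Aut^+(E_n)$. Thus every fiber of $\Aut^+(E_n)\to\Map(E_{n-1},E_n)$ is contractible. \hfill\qed

\begin{rem}
The hypothesis $m=n-1$ enters in the last degree count of Lemma~\ref{lem:duality}. In codimension $q$ the summand $\Z^k$ would lie in degree $q-1$, as it does for the complement of $k$ parallel planes of codimension $q$. The integers enter in Lemma~\ref{lem:bin}(b). A commutative $\Q$-algebra of dimension two can be a field or a ring of dual numbers, and then it does not provide two sides.
\end{rem}

\section{Connection to embedding calculus}\label{sec:calculus}

For a manifold $M$ without boundary, let $\cO(M)$ be the poset of open subsets that are diffeomorphic to a finite disjoint union of open balls. The limit of the Goodwillie--Weiss tower \cite{Weiss} is
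\[
T_\infty\Emb(M,N)=\lim_{W\in\cO(M)^{\mathrm{op}}}\Emb(W,N).
\]
A compact manifold with no boundary condition is replaced by its interior. If there is a condition on a part of the boundary, one uses instead the disjoint unions of an open collar of that part with finitely many balls.

\subsection{Long hypersurfaces}
Let $\overline{\Emb}_\partial(D^d,D^n)$ be the space of embeddings modulo immersions, and put $\overline{\Diff}_\partial(D^n)=\overline{\Emb}_\partial(D^n,D^n)$. For all $d\leq n$ one has $T_\infty\overline{\Emb}_\partial(D^d,D^n)\simeq\Omega^{d+1}\Map(E_d,E_n)$, by \cite{BW,DT}. So Theorem~\ref{thm:main} gives a space level form of the Cerf lemma for the Goodwillie--Weiss tower, whose real homological analogue is discussed in the last section of \cite{TW}.

\begin{cor}
For $n\geq3$ there are weak equivalences
\[
T_\infty\overline{\Emb}_\partial(D^{n-1},D^n)\simeq\Omega^n\Aut(E_n),\qquad
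\Omega\,T_\infty\overline{\Emb}_\partial(D^{n-1},D^n)\simeq T_\infty\overline{\Diff}_\partial(D^n).
\]
\end{cor}

The second equivalence is induced by $\iota^*$. We do not compare it here with the scanning map.

\subsection{Complements}
For an open subset $W$ of a manifold $N$, put
\[
N-W=\lim_{L\subset W}\,(N\setminus L),
\]
where $L$ runs over the compact codimension zero submanifolds of $W$. If $W$ is diffeomorphic to the interior of a compact manifold, this system is constant up to homotopy along a cofinal sequence. In particular $N-\inte K\simeq N\setminus K$ for a compact codimension zero submanifold $K$. If $W$ is a union of $r$ balls, then $N-W$ is equivalent to $N$ with $r$ points removed.

\begin{prop}\label{prop:complement}
Let $N$ be as in Theorem~\ref{thm:ie}, and let $K\subset N$ be a compact submanifold of codimension zero. Then there is an equivalence under $N\setminus K$,
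\[
\lim_{W\in\cO(\inte K)^{\mathrm{op}}}(N-W)\simeq\langle\Z^{N\setminus K}\rangle.
\]
In particular, if every component of $N\setminus K$ is simply connected, then $N\setminus K\to\lim_W(N-W)$ is an equivalence.
\end{prop}

\begin{proof}
The spaces $N-W$ are simply connected and of finite type. The functor $W\mapsto N-W$ inverts isotopy equivalences. The localization of $\cO(\inte K)$ at the isotopy equivalences is sifted \cite[\S2]{AFT}, and a localization functor is cofinal. So Lemma~\ref{lem:bin}(a) applies, and it suffices to show that
\begin{equation}\label{equ:alexander}
\colim_WC^*(N-W)\longrightarrow C^*(N\setminus K)
\end{equation}
is an equivalence.

For $W\in\cO(\inte K)$ and for $W=\inte K$, the fiber of $C^*(N)\to C^*(N-W)$ is
\[
\colim_{L\subset W}C^*(N,N\setminus L)=C^*_c(W)\simeq C_{n-*}(W).
\]
The last step is Poincar\'e duality, and the identification is natural in $W$. The poset $\cO(\inte K)$ is weakly contractible, and $\colim_WW\simeq\inte K$ by \cite[Theorem~A.3.1]{HA}. Hence \eqref{equ:alexander} is an equivalence. The last assertion follows from Lemma~\ref{lem:bin}(d).
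\end{proof}

\subsection{Proof of Theorem \ref{thm:ie}}
The reduction to Proposition~\ref{prop:complement} follows the pattern of \cite[\S6]{KnK}. It uses the following descent property. Let $\cV$ be a poset of open subsets of a manifold $M$. Suppose that, for each finite subset of $M$, the members of $\cV$ containing it form a non-empty downward directed set. Then
\begin{equation}\label{equ:descent}
T_\infty\Emb(M,N)\simeq\lim_{V\in\cV^{\mathrm{op}}}T_\infty\Emb(V,N).
\end{equation}
Indeed, $T_\infty\Emb(M,N)$ is the space of maps from $\Emb(-,M)$ to $\Emb(-,N)$ as presheaves on disjoint unions of balls \cite{BW0}. Moreover $\Emb(-,M)=\colim_V\Emb(-,V)$, by \cite[Theorem~A.3.1]{HA} applied to the framed configuration spaces of $M$.

We identify $K$ with $e(K)$. Let $\cV$ consist of the open subsets $V=K^+\sqcup O$ of $\inte M$, where $K^+$ is the union of $K$ with an open exterior collar and $O$ is a finite disjoint union of open balls. Then \eqref{equ:descent} applies. By ordinary isotopy extension, the first term of the sequence in Theorem~\ref{thm:ie} is
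\[
\lim_{V\in\cV^{\mathrm{op}}}\fib_e\bigl(\Emb(V,N)\to\Emb(K,N)\bigr).
\]
It is therefore enough to prove, for each $V\in\cV$, that the natural map
\begin{equation}\label{equ:fibers}
\fib_e\bigl(\Emb(V,N)\to\Emb(K,N)\bigr)\longrightarrow\fib_e\bigl(T_\infty\Emb(V,N)\to T_\infty\Emb(K,N)\bigr)
\end{equation}
is an equivalence. This will also give the compatibility with the usual fiber sequence.

By isotopy invariance we may replace $V$ by $\inte K\sqcup O$. Apply \eqref{equ:descent} to the subsets $W\sqcup O$ with $W\in\cO(\inte K)$. The target of \eqref{equ:fibers} becomes
\[
\lim_W\fib_e\bigl(\Emb(W\sqcup O,N)\to\Emb(W,N)\bigr).
\]
Let $r$ be the number of balls in $O$, and write $\Conf_r^{\mathrm{fr}}$ for the space of ordered configurations of $r$ points with tangent frames. For a compact codimension zero submanifold $L\subset W$, the fiber of $\Emb(L\sqcup O,N)\to\Emb(L,N)$ over the inclusion is naturally equivalent to $\Conf_r^{\mathrm{fr}}(N\setminus L)$. So \eqref{equ:fibers} is the map
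\begin{equation}\label{equ:conf}
\Conf_r^{\mathrm{fr}}(N\setminus K)\longrightarrow\lim_W\,\lim_{L\subset W}\Conf_r^{\mathrm{fr}}(N\setminus L).
\end{equation}

We show that \eqref{equ:conf} is an equivalence by induction on $r$, the case $r=0$ being trivial. Assume it for $r$. Then every point of the target comes from a framed configuration $S\subset N\setminus K$. It suffices to compare the fibers over $S$ of the maps that forget the $(r+1)$-st point. Put $N'=N\setminus S$. The map on these fibers is the pullback of
\[
N'\setminus K\longrightarrow\lim_W(N'-W)
\]
along the frame bundle of $N'$. Here we use that limits over weakly contractible categories commute with pullback along a fixed map. Since $n\geq3$, the manifold $N'$ and the components of $N'\setminus K$ are simply connected. Proposition~\ref{prop:complement} now finishes the proof. \hfill\qed

\begin{rem}\label{rem:sharp}
The condition on the complement cannot be dropped. Let $n\geq5$, and let $C\subset S^n$ be a regular neighborhood of an acyclic $2$-complex with non-trivial fundamental group. Let $K$ be the closure of $S^n\setminus C$. By Proposition~\ref{prop:complement}, $\lim_W(S^n-W)$ is contractible. So for $r=1$ the map \eqref{equ:conf} goes from the frame bundle of $C$ to $O(n)$, and it is not an equivalence.
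\end{rem}

\subsection{Proof of Theorem \ref{thm:defect}}
We need a special case of the convergence theorem of Krannich and Kupers, which improves on that of Goodwillie, Klein and Weiss \cite{GW,GK}.

\begin{thm*}[\cite{KK2}]
Let $M$ be a compact simply connected spin manifold of dimension $n\geq5$ with $\partial M=\partial_0M\sqcup S^{n-1}$, where $\partial_0M$ may be empty. Let $N$ be an $n$-manifold, and fix an embedding $\partial_0M\to\partial N$. Then $\Emb_{\partial_0}(M,N)\to T_\infty\Emb_{\partial_0}(M,N)$ is a weak equivalence.
\end{thm*}

Since $N$ is simply connected, $P$ has a tubular neighborhood $K\cong P\times[-1,1]$, and $N\setminus\inte K=N_-\sqcup N_+$. We first note that
\begin{equation}\label{equ:thicken}
\Phi(P,N)\simeq\Phi(K,N).
\end{equation}
Indeed, for open $W\subset P$ the map $\Emb(W\times\R,N)\to\Emb(W,N)$ is pulled back from the corresponding map of spaces of formal immersions. In both cases the fiber is the space of trivializations of the normal line bundle. By \eqref{equ:descent}, applied to the subsets $W\times\R$ with $W\in\cO(P)$, the map $T_\infty\Emb(K,N)\to T_\infty\Emb(P,N)$ is pulled back from formal immersions as well. This gives \eqref{equ:thicken}.

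Next, consider embeddings of $M_-\sqcup M_+$ in $M'_-\sqcup M'_+$, where each $M_\pm$ is connected and has a non-empty part of its boundary fixed in $M'_\pm$. A point of $T_\infty\Emb_\partial$ has an underlying continuous map, which must send $M_\pm$ to $M'_\pm$. So only embeddings that respect the signs contribute to the limit, and $\Phi_\partial$ is the product of the two corresponding spaces.

Choose closed discs $D_\pm\subset\inte N_\pm$ and put $M_1=N\setminus\inte(D_-\sqcup D_+)$. Let $M_2$ be the complement in $N$ of the interior of a smaller concentric disc in $D_+$. Then $K\subset M_1\subset M_2$, and the complements of $K$ and of $M_1$ have simply connected components. We apply Theorem~\ref{thm:ie} to both inclusions and compare with the usual fiber sequences.

For $K\subset M_1$ we get a fiber sequence
\[
\prod_\pm\Phi_\partial(N_\pm\setminus\inte D_\pm,N_\pm)\longrightarrow\Phi(M_1,N)\longrightarrow\Phi(K,N).
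\]
The first term is contractible by the convergence theorem. Hence $\Omega\Phi(M_1,N)\simeq\Omega\Phi(K,N)$.

The manifold $M_2\setminus\inte M_1$ is the disjoint union of $D_-$ and a collar of $\partial D_+$, and the collar contributes a contractible factor. So for $M_1\subset M_2$ we get a fiber sequence
\[
\Phi_\partial(D_-,D_-)\longrightarrow\Phi(M_2,N)\longrightarrow\Phi(M_1,N).
\]
The middle term is contractible by the convergence theorem. Hence $\Omega\Phi(M_1,N)\simeq\Phi_\partial(D^n,D^n)$. Together with \eqref{equ:thicken} this proves the theorem. \hfill\qed

\end{document}
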